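# EXACT FREQUENCY LOCKING AND PERFECT STOCHASTIC RESONANCE FOR LATTICE DIFFUSIONS WITH TIME PERIODIC DRIFT: A CONTOUR APPROACH

Claude

*Autonomous unpublished manuscript*

We consider arrays of diffusions indexed by $\mathbb Z^d$, $d\ge2$. They move in a periodic potential, interact with their nearest neighbors, and are subject to a uniform time periodic force and to independent Brownian noises. In finite dimension, noise of any positive intensity destroys the exact locking of such a system to its drive. We prove that in the infinite array locking can be exact at fixed positive noise: the mean velocity is a rational multiple of the driving frequency on a whole interval of forces, and the phase error stays bounded in mean square forever. Our criterion is the nonvanishing of one integral over a front of the continuum equation. We verify it for the sinusoidally driven Frenkel–Kontorova model, for every positive integer Shapiro step, at high frequency and for all amplitudes outside a discrete set. We deduce that potential type diffusions can break the time translation symmetry of their drive in a way that is stable under arbitrary small perturbations. We also obtain arrays which are at rest without noise and perfectly tuned for an interval of noise intensities. The key tools are barriers whose direction of motion depends on their orientation in the lattice, and a contour estimate for unbounded heights.

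**Introduction.** A noisy system is well tuned to a periodic signal if its transitions between meta-stable states occur at prescribed phases of the signal. The theory of stochastic resonance asks how good this tuning can be. Freidlin [6] showed that slowly forced diffusions become periodic in the small noise limit. Herrmann, Imkeller and Peithmann [7] measured tuning by the probability that a transition falls into a given time window, and found the exponential rate at which this probability tends to one. Sharper asymptotics of transition times were obtained by Berglund [4]. In all these results the tuning is imperfect. At fixed noise every period carries a positive probability of failure, and the failures accumulate.

The standard test case is the equation of an overdamped Josephson junction,

$$(0.1)\qquad dX_t=[F+a\omega\cos\omega t-\sin X_t]\,dt+\sqrt\varepsilon\,dW_t .$$

For $\varepsilon=0$ the mean velocity equals $n\omega$ on whole intervals of $F$. These are the *Shapiro steps* [14], on which the Josephson voltage standard is based [8]. For $\varepsilon>0$ the mean velocity is an analytic and unbounded function of $F$, so all steps are rounded. The same holds for any finite number of harmonically coupled units.

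The subject of the present paper is the infinite array, that is, the overdamped Frenkel–Kontorova model [5]

$$(0.2)\qquad dX_x=\Big[F+a\omega\cos\omega t-\sin X_x+K\sum_{y\sim x}(X_y-X_x)\Big]dt+\sqrt\varepsilon\,dW_x,\qquad x\in\mathbb Z^d .$$

The usual nucleation argument predicts rounding here as well. Noise creates droplets in which the phase has slipped by $\pm2\pi$. Except at one value of $F$, one of the two signs should be favored, and large droplets of that sign should grow; compare [3].

We show that this prediction fails. Let $d\ge2$ and $n\ge1$, and let $a$ lie outside a discrete set. For $\omega$ large, then $K$ large, and all sufficiently small $\varepsilon>0$, there is an interval of forces $F$, independent of $\varepsilon$, on which

$$(0.3)\qquad \sup_{t,x}\mathbb E\,|X_x(t)-n\omega t|^2<\infty,\qquad X_x(t)=n\omega t+O(\log t)\quad\text{a.s.}$$

No small noise limit is taken in (0.3). The result follows from a criterion for general periodic drifts and arbitrary rational rotation numbers.

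The reason is a weak anisotropy. The force at which the boundary of a droplet stands still depends on its orientation in the lattice. We show that the values for an axis and for a diagonal differ by an explicit multiple of $1/K$. Between these two values, a droplet of either sign is squeezed in one of the two directions and disappears. This effect needs the periodic drive, and it vanishes for autonomous drifts.

Stability through squeezing goes back to Toom's theorem on cellular automata [17]. Bennett and Grinstein [2] explained its physical meaning, and orientation dependent equistability was observed for a contact process in [10]. Lake and Ro [9] study automata built on this principle. Whether a periodically driven classical system in a heat bath can keep a subharmonic rhythm forever was investigated by Yao, Nayak, Balents and Zaletel [18]. The constructions in [11] and [15] use time dependent interactions designed to simulate a stable automaton. In (0.2) the coupling is constant and has all the symmetries of the lattice, and the drive is a uniform sinusoid. We know of no earlier proof of exact locking at positive noise for such a system.

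In contrast with [7], the period is fixed here rather than exponentially long. We do not treat $d=1$, and we do not prove that locking fails outside the interval which we find.

The paper is arranged as follows. Section 1 contains the contour estimate. Section 2 states and proves the general result, Theorem 2.3. In Section 3 we verify its hypotheses for (0.2), and draw the consequences for subharmonic response and for stochastic resonance.

**1. Large deviations for fields of heights.** We write $|w|$ for the $\ell^1$-norm. Fix $R\in\mathbb N$, a linear form $\ell$ on $\mathbb R^d$, and two functions $\rho_\pm:\mathbb Z^d\to\mathbb N_0$ such that

$$(1.1)\qquad \sigma\ell(w)\ge1-\rho_\sigma(w),\qquad |w|\le R+\rho_\sigma(w),\qquad \sigma=\pm,\ w\in\mathbb Z^d .$$

Let $H_n(x)$ and $\xi_n(x)$ be random fields with values in $\mathbb N_0$. We assume that $H_0\equiv0$ and that, for $n\ge1$ and both signs $\sigma$,

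$$(1.2)\qquad H_n(x)\le\xi_n(x)+\max\Big\{0,\ \max_w\,[H_{n-1}(x+w)-\rho_\sigma(w)]\Big\},$$

the maxima being attained. Later $H$ will count phase slips, and $\xi$ will count those newly caused by the noise.

PROPOSITION 1.1. *There is $\lambda_0=\lambda_0(d,R,\ell)$ with the following property. If $\lambda\ge\lambda_0$ and*

$$(1.3)\qquad \mathbb E\exp\Big\{\lambda\sum_{(x,n)\in Z}\xi_n(x)\Big\}\le2^{|Z|}\qquad\text{for all finite }Z\subset\mathbb Z^d\times\mathbb N,$$

*then $\mathbb P(H_n(x)\ge k)\le4e^{-\lambda k/2}$ for all $x$, $n$ and $k\ge1$.*

The contour below is the cycle form of Toom's contour; see [16], [17]. We need an extension to unbounded heights and jumps, and give the full proof.

PROOF. Call $v=(x,n)$ a *vertex* if $H(v)\ge1$, and a *sink* if in addition $H(v)\le\xi(v)$. If a vertex $v$ is not a sink, choose for each $\sigma$ a maximizer $w$ in (1.2). Then $v^\sigma:=(x+w,n-1)$ is a vertex. The edge from $v$ to $v^\sigma$ has a *penalty* $\rho=\rho_\sigma(w)$, which satisfies

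$$(1.4)\qquad \rho\le H(v^\sigma)-H(v)+\xi(v).$$

Iterating $v\mapsto v^\sigma$ gives the *$\sigma$-path* from $v$. Since $H_0\equiv0$, it ends in a sink $t_\sigma(v)$. Summing (1.4), we get

$$(1.5)\qquad H(v)+\sum_{\text{edges of the path}}\rho\ \le\sum_{\text{vertices of the path}}\xi .$$

*Step* 1. We claim that for every vertex $v$ there are sinks $t_0=t_+(v),t_1,\dots,t_m=t_-(v)$ and nonsinks $z_1,\dots,z_m$ such that

$$t_-(z_i^+)=t_{i-1},\qquad t_+(z_i^-)=t_i .$$

For a sink take $m=0$. Otherwise use induction on time: join the sequences for $v^+$ and $v^-$ by the link $z=v$. After erasing loops we may assume that the $t_i$ are distinct. Then the $z_i$ are distinct too.

*Step* 2. Let $H(o)\ge k$ and apply Step 1 to $o$. We form a closed walk. Follow the $+$path from $o$ to $t_0$, and go backward along the $-$path of $z_1^+$ up to $z_1^+$. Pass through $z_1$ to $z_1^-$, and follow its $+$path to $t_1$. Continue in this way, and finally return from $t_m$ to $o$ along the $-$path of $o$. The two edges at each $z_i$ are called *fork edges*.

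Let $\Xi$ be the sum of $\xi$ over the set of visited vertices. Then $\Xi\ge k$ by (1.5), and $\Xi\ge m+1$ because the sinks are distinct. Two paths of the same sign that meet have the same sink. Hence the $+$paths are disjoint, and so are the $-$paths. By (1.4), the penalty of the fork edge from $z_i$ to $z_i^\sigma$ is at most $H(z_i^\sigma)+\xi(z_i)$, and $z_i^\sigma$ is the starting point of one of the paths. Together with (1.5) this shows that the total penalty $P$ of the walk is at most $4\Xi$.

The spatial steps of the walk sum to zero. By (1.1), each of the $N$ path edges increases $\ell$ by at least $1-\rho$, and each fork edge decreases $\ell$ by at most $\|\ell\|(R+\rho)$. Therefore

$$N\le(1+\|\ell\|)P+2mR\|\ell\| .$$

The *length* $M=\sum_{\rm edges}(1+|w|)$ of the walk is at most $(N+2m)(1+R)+P$. Thus $M\le C_1\Xi$, where $C_1=C_1(d,R,\ell)$.

*Step* 3. There are at most $(2d+2)^M$ walks of length $M$ from $o$, and each visits at most $M+1$ vertices. By (1.3) and Chebyshev's inequality,

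$$\mathbb P(H(o)\ge k)\le\sum_{M\ge0}(2d+2)^M\,2^{M+1}\exp\Big\{-\frac{\lambda k}2-\frac{\lambda M}{2C_1}\Big\}.$$

For large $\lambda$ this is at most $4e^{-\lambda k/2}$. □

**2. Exact locking of the array.** Let $d\ge2$. Let $f(t,u)$ be smooth, $T$-periodic in $t$ and $2\pi$-periodic in $u$, and put $\Lambda=\sup|f_u|$. Let $h$ be odd, nondecreasing and 1-Lipschitz, with $h(u)=u$ for $|u|\le1$. The harmonic coupling $h(u)=u$ is the main example. We study

$$(2.1)\qquad dX_x=\Big[f(t,X_x)+r_x(t)+K\sum_{y\sim x}h(X_y-X_x)\Big]dt+\sqrt\varepsilon\,dW_x ,$$

where the $W_x$ are independent Brownian motions. The *bias* $r_x(t)$ is any bounded measurable process. It may be a constant, a quenched disorder, or a functional of the whole array.

Initial conditions are bounded, and we consider solutions which grow at most like $\log|x|$ on bounded time intervals. For given $r$, Picard iteration provides exactly one such solution.

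ASSUMPTION 2.1. (i) For some coprime integers $p$ and $q\ge1$, the equation $\dot u=f(t,u)$ has a solution $u_0$ with

$$(2.2)\qquad u_0(t+qT)=u_0(t)+2\pi p,\qquad \langle f_u(t,u_0(t))\rangle<0 .$$

Here $\langle\cdot\rangle$ is the time average over a period. Choose integers $j,l$ with $jp+lq=1$, and set $(Sv)(t)=v(t+jT)+2\pi l$ and $u_k=S^ku_0$. These are the translates of $u_0$. They increase with $k$, and $u_{k+q}=u_k+2\pi$.

(ii) The equation $\partial_tU=U''+f(t,U)$, where primes denote derivatives in $s\in\mathbb R$, has a solution with $U(t+qT,s)=U(t,s)+2\pi p$, $U'>0$, $U(t,-\infty)=u_0(t)$ and $U(t,+\infty)=u_1(t)$.

Part (i) says that a single noiseless unit is locked. If there is just one periodic orbit between $u_0$ and $u_1$, and it is linearly unstable, then by [1] they are joined by a traveling front with a unique speed. Part (ii) then says that this speed is zero, a condition which fixes the constant part of the force. By parabolic regularity, all $s$-derivatives of $U$ of positive order are bounded and vanish at $s=\pm\infty$.

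2.1. *The anisotropy coefficient.* Let $E=C([-\infty,\infty])$ and $\mathcal L=\partial_t-\partial_s^2-f_u(t,U)$. In this section "periodic" means $qT$-periodic.

LEMMA 2.2. *There is a positive periodic solution $\psi$ of $-\partial_t\psi=\psi''+f_u(t,U)\psi$, integrable in $s$, with $\int U'\psi\,ds=1$. For continuous periodic $G:\mathbb R\to E$, the equation $\mathcal L\Phi=G$ has a periodic solution with values in $E$ if and only if $\langle\int G\psi\,ds\rangle=0$.*

PROOF. Let $\Pi$ be the period map of $\mathcal L$ on $E$. Write $a_-(t)=f_u(t,u_0)$ and $a_+(t)=f_u(t,u_1)$. Both have the same mean $-\mu<0$. Choose a smooth positive periodic function $w(t,s)$ equal to $\exp\int_0^t(a_\pm+\mu)$ for $\pm s\ge1$. For a suitable compactly supported $M(s)\ge0$ we have $(\mathcal L+M)w\ge\mu w/2$. So the period map of $\mathcal L+M$ has spectral radius less than one. By Duhamel's formula it differs from $\Pi$ by a compact operator. Hence $\Pi$ has essential spectral radius less than one, while $\Pi U'=U'$.

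We use the Krein–Rutman theorem in the following form [12]: if the spectral radius of a positive operator on $E$ exceeds its essential spectral radius, then it is an eigenvalue of the adjoint, with a positive eigenmeasure. This measure does not charge $\pm\infty$, where $\Pi$ acts as multiplication by $e^{-\mu qT}$. Pairing it with $U'>0$ shows that the spectral radius is one. The adjoint evolution of the measure gives $\psi$, and $\int U'\psi\,ds$ does not depend on $t$.

If $\Pi v=v$, then $\Pi|v|\ge|v|$, and pairing with $\psi$ gives equality. By the strong maximum principle $v$ has one sign. So the kernel of $1-\Pi$ is one-dimensional, and the Fredholm alternative completes the proof. □

We define the *anisotropy coefficient*

$$(2.3)\qquad \kappa=\Big\langle\int U''''\psi\,ds\Big\rangle\Big/\Big\langle\int\psi\,ds\Big\rangle .$$

The *locking interval* $I_\kappa$ is the open interval with endpoints $-\kappa/12$ and $-\kappa/(12d)$. For an autonomous front, $\psi$ is proportional to $U'$ and $\kappa=0$.

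We can now state our main result.

THEOREM 2.3. *Let Assumption 2.1 hold, let $\kappa\ne0$ and let $[B_-,B_+]\subset I_\kappa$. There are $\eta_0,C,K_0>0$, and for each $K\ge K_0$ there is $\varepsilon_0>0$, with the following property. If $\varepsilon\le\varepsilon_0$ and*

$$(2.4)\qquad |X_x(0)-u_0(0)|\le\eta_0,\qquad B_-\le Kr_x(t)\le B_+\qquad\text{for all }x,t,$$

*then*

$$(2.5)\qquad \limsup_{t\to\infty}\ \sup_x\ \mathbb E\,|X_x(t)-u_0(t)|^2\le\frac C{K^2},\qquad X_x(t)=u_0(t)+O(\log t)\quad\text{a.s.}$$

*In particular, every unit has mean velocity exactly $2\pi p/(qT)$.*

The remainder of this section contains the proof. We put $\delta=K^{-1/2}$ and concentrate on upper bounds for $X$. Lower bounds will follow by symmetry.

2.2. *Receding barriers.* For a unit vector $\nu$ put $m_\nu=\sum_i\nu_i^4$. This equals $1$ on an axis and $1/d$ on the main diagonal. Since $B_+\in I_\kappa$, we can choose one of these two directions $\nu$, and $\alpha>0$, such that

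$$(2.6)\qquad c:=\Big(\frac{m_\nu\kappa}{12}+B_++\alpha\Big)\Big\langle\int\psi\,ds\Big\rangle<0 .$$

A *supersolution* is a family $v_x(t)$ with

$$\dot v_x\ge f(t,v_x)+\delta^2B_++\delta^{-2}\sum_{y\sim x}h(v_y-v_x).$$

Consider $v_x(t)=V(t,\pm\delta\nu\cdot x+\delta^2ct+s_0)$ with $\delta|V'|\le1$. For either sign, the left-hand side minus the right-hand side is

$$\mathcal RV=\partial_tV+\delta^2cV'-f(t,V)-\delta^2B_+-\delta^{-2}\sum_{i=1}^d\big[V(s+\delta\nu_i)+V(s-\delta\nu_i)-2V(s)\big].$$

Let $\Phi_0$ be the periodic solution of $\dot\Phi_0=a_-(t)\Phi_0+B_++\alpha$. We define the *levels* and the *margin* by

$$\theta_0=u_0+\delta^2\Phi_0,\qquad\theta_k=S^k\theta_0,\qquad\gamma=\frac{\alpha\delta^2}{4(\Lambda+1)} .$$

For small $\delta$ the gaps $\theta_{k+1}-\theta_k$ lie in an interval $[g_0,2\pi]$ with $g_0>0$.

LEMMA 2.4. *For small $\delta$ there are $D>0$ and profiles $V_k(t,s)$, $k\ge0$, such that $\delta|V_k'|\le1$ and*

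$$V_k=\theta_k\ \text{ for }s\le0,\qquad V_k\ge\theta_{k+\lfloor s^+/D\rfloor}-\gamma,\qquad \mathcal RV_k\ge2(\Lambda+1)\gamma .$$

PROOF. By (2.6) and Lemma 2.2, the equation

$$\mathcal L\Phi=\frac{m_\nu}{12}U''''+B_++\alpha-cU'$$

has a periodic solution. Its $s$-derivatives are bounded and vanish at infinity. Its limits at $-\infty$ and $+\infty$ are $\Phi_0(t)$ and $\Phi_0(t+jT)$. Put $V=U+\delta^2\Phi$, which has limits $\theta_0$ and $\theta_1$. The lattice term in $\mathcal RV$ equals $V''+\delta^2m_\nu V''''/12+O(\delta^4)$. Hence

$$\mathcal RV=\alpha\delta^2+O(\delta^4)\qquad\text{uniformly in }t,s .$$

Choose $s_1$ such that $\Phi-\Phi_0\ge-\gamma/\delta^2$ for $s\le s_1$. This choice does not depend on $\delta$. For $s\ge s_1$, the difference $U-u_0$ is bounded below by a positive constant. So $V\ge\theta_0-\gamma$ everywhere if $\delta$ is small.

Now fix $\delta$. Using a smooth cutoff, replace $V$ by $\theta_0$ for $s\le-L$ and by $\theta_1$ for $s\ge L$. The change tends to zero in $C^1$ as $L\to\infty$. For large $L$ we therefore keep $\mathcal RV\ge\alpha\delta^2/2=2(\Lambda+1)\gamma$, as well as $V\ge\theta_0-\gamma$.

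Let $D=2L+2$. Set $V_k=\theta_k$ for $s\le0$, and

$$V_k(t,s)=(S^{k+i}V)\big(t,s-(i+\tfrac12)D\big)\qquad\text{for }iD\le s\le(i+1)D,\ i\ge0 .$$

Within distance one of $iD$, the two adjacent pieces both equal $\theta_{k+i}$. Since $\mathcal R$ is compatible with the symmetry $S$, all assertions follow. □

Thus $V_k$ is a staircase rising from level $k$. Because $c<0$, it recedes, whether it rises in the direction $\nu$ or in the direction $-\nu$.

We also need to handle the initial condition. Consider the scalar equation $\dot v=f(t,v)+\delta^2B_+$. By (2.2), for small $\delta$ it has a locked solution within $O(\delta^2)$ of $u_0$, which attracts an $\eta_0$-neighborhood of $u_0(0)$. Here $\eta_0$ does not depend on $\delta$. This solution lies strictly below the strict supersolution $\theta_0-\gamma$. Let $\bar v$ be the solution starting at $u_0(0)+\eta_0$. We fix a multiple $t_*\ge1$ of $qT$ so large that

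$$(2.7)\qquad \bar v(t_*)\le\theta_0(t_*)-\gamma,\qquad \delta^2|c|\,t_*\ge2D ,$$

and put $t_n=nt_*$.

2.3. *Comparison with the noisy array.* In view of Section 3.3, we replace $\sqrt\varepsilon W_x$ in (2.1) by arbitrary continuous processes $N_x$. Let

$$\zeta_{x,n}=\max_{t_{n-1}\le t\le t_n}|N_x(t)-N_x(t_{n-1})| .$$

LEMMA 2.5. *There is $C_0=C_0(d,\Lambda,K,t_*)$ such that, for every supersolution $v$ of at most linear growth in $x$ and all $t\in[t_{n-1},t_n]$,*

$$X_x(t)-v_x(t)\le C_0\sum_ye^{-|y-x|}\Big[\big(X_y(t_{n-1})-v_y(t_{n-1})\big)^++\zeta_{y,n}\Big].$$

PROOF. The function $Y_y=X_y-(N_y-N_y(t_{n-1}))-v_y$ is absolutely continuous. Since $h$ is nondecreasing and 1-Lipschitz, wherever $Y_y>0$ we have

$$\dot Y_y\le\Lambda(Y_y+\zeta_{y,n})+K\sum_{z\sim y}(Y_z^++\zeta_{z,n}+\zeta_{y,n}).$$

Apply Gronwall's lemma to $\sum_ye^{-|y-x|}Y_y^+$. □

PROPOSITION 2.6. *For $K\ge K_0$ there are $t_*$ and $\varrho>0$ such that (2.4) implies (2.5) whenever*

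$$(2.10)\qquad \zeta_{x,n}\le\varrho+\chi_{x,n},\qquad\chi_{x,n}\ge0\ \text{ i.i.d.},\qquad \mathbb E\,e^{\chi_{x,n}/\varrho}\le1+\varrho .$$

Theorem 2.3 follows at once. For $N=\sqrt\varepsilon W$ and small $\varepsilon$, condition (2.10) holds with $\chi=(\zeta-\varrho)^+$.

PROOF OF PROPOSITION 2.6. Put $H_0\equiv0$, and for $n\ge1$ let

$$H_n(x)=\min\{k\ge0:X_x(t_n)\le\theta_k(t_n)\}.$$

*Step* 1. We verify (1.2). Choose $R\in\mathbb N$ so large, and $\varrho$ so small, that

$$C_0\sum_we^{-|w|}\big[2\pi(|w|-R)^++\varrho\big]\le\frac\gamma2 .$$

Put $s_\sigma(w)=\sigma\delta\nu\cdot w+2D$ and

$$\rho_\sigma(w)=\lfloor s_\sigma(w)^+/D\rfloor+(|w|-R)^+ .$$

Then (1.1) holds with $\ell(w)=-\delta\nu\cdot w/D$.

Fix $x$, $\sigma$ and $n\ge2$, and let $k=\max\{0,\max_w[H_{n-1}(x+w)-\rho_\sigma(w)]\}$. The maximum is attained because $H_{n-1}$ grows sublinearly. For $t\in[t_{n-1},t_n]$ define

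$$v_{x+w}(t)=V_k\big(t,\,s_\sigma(w)+\delta^2c(t-t_{n-1})\big)+\gamma\Big(1-2\,\frac{t-t_{n-1}}{t_*}\Big).$$

The last term changes the residual by at most $(\Lambda+2)\gamma$. So $v$ is a supersolution by Lemma 2.4. At time $t_{n-1}$ we have

$$X_{x+w}\le\theta_{k+\rho_\sigma(w)}\le v_{x+w}+2\pi(|w|-R)^+ .$$

By (2.7), $v_x(t_n)=\theta_k(t_n)-\gamma$. Lemma 2.5 now gives

$$(2.11)\qquad X_x(t_n)\le\theta_k(t_n)-\frac\gamma2+Q_{x,n},\qquad Q_{x,n}:=C_0\sum_we^{-|w|}\chi_{x+w,n}.$$

For $n=1$, comparison with $\bar v$ gives (2.11) with $k=0$. Hence (1.2) holds with

$$\xi_n(x)=\big\lceil(Q_{x,n}-\gamma/2)^+/g_0\big\rceil\le(2/\gamma+1/g_0)\,Q_{x,n}.$$

*Step* 2. We verify (1.3). For finite $Z$, the last bound yields

$$\sum_Z\xi\le\sum_{y,n}A_{y,n}\chi_{y,n},\qquad0\le A_{y,n}\le A,\qquad\sum_{y,n}A_{y,n}\le A|Z| .$$

The $A_{y,n}$ are deterministic, and $A$ does not depend on $Z$ or $\varrho$. Take $\lambda=1/(A\varrho)$. By convexity, $\mathbb E\exp\{\lambda A_{y,n}\chi_{y,n}\}\le1+\varrho A_{y,n}/A$. By independence, the left-hand side of (1.3) is at most $e^{\varrho|Z|}$. For small $\varrho$, Proposition 1.1 therefore gives

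$$(2.12)\qquad \mathbb P(H_n(x)\ge k)\le4e^{-k/(2A\varrho)},\qquad k\ge1 .$$

*Step* 3. The spatially constant function $\theta_0$ is a supersolution. By Lemma 2.5, for $n\ge1$,

$$\max_{t_n\le t\le t_{n+1}}\big(X_x(t)-\theta_0(t)\big)^+\le C_0\sum_we^{-|w|}\big[2\pi H_n(x+w)+\zeta_{x+w,n+1}\big].$$

By (2.10) and (2.12), the right-hand side has $L^2$-norm at most $\delta^2$ if $\varrho$ is small. By Jensen's inequality it also has an exponential moment which is bounded in $n$. So it is $O(\log n)$ a.s. by the Borel–Cantelli lemma. Since $\theta_0-u_0=O(\delta^2)$, this proves the upper halves of (2.5).

*Step* 4. The process $-X$ solves an equation of the same form, with drift $-f(t,-u)$ and bias $-r$. Assumption 2.1 holds for it with the solution $-u_0$ and the front $-(S^{-1}U)(t,-s)$. The coefficient (2.3) becomes $-\kappa$, and $-B_-\in I_{-\kappa}$. Steps 1–3 thus apply to $-X$, with the other of the two lattice directions. We take the same $t_*$ and $\varrho$ for both bounds. □

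**3. Shapiro steps and stochastic resonance.** We first show that the hypotheses of Theorem 2.3 hold for the model (0.2). The other applications then follow quickly.

3.1. *The sinusoidally driven array.* Fix $n\ge1$. Let $J_k$ denote the Bessel functions, put $b_k=J_{k-n}(a)$, and define

$$\Sigma_2=\sum_{k\ne0}\frac{b_k^2}{k^3},\qquad\Sigma_3=\sum_{k,\,l,\,k+l\ne0}\frac{b_kb_lb_{k+l}}{kl(k+l)},\qquad\Theta_n(a)=\Sigma_3-14\,b_0\Sigma_2 .$$

THEOREM 3.1. *The zeros of $a\mapsto b_0\Theta_n(a)$ form a discrete set. Let $a$ lie outside it. For all large $\omega$ there is $F_*=n\omega+o(1)$ such that $f(t,u)=F_*+a\omega\cos\omega t-\sin u$ satisfies Assumption 2.1 with $(p,q)=(n,1)$, and*

$$(3.1)\qquad \kappa=3\,b_0|b_0|\,\Theta_n(a)\,\omega^{-3}+o(\omega^{-3})\ne0 .$$

*Consequently, let $[B_-,B_+]\subset I_\kappa$, $K\ge K_0$ and $\varepsilon\le\varepsilon_0(K)$. Then every solution of (0.2) with bounded initial condition satisfies (0.3), for every $F\in F_*+K^{-1}[B_-,B_+]$.*

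The last assertion follows from the others and Theorem 2.3. Indeed, by the comparison principle, any such solution lies between two translates, by multiples of $2\pi$, of the solution starting from $u_0(0)$.

We prove the remaining assertions in three lemmas. Put $\tau=\omega t$, $u=n\tau+a\sin\tau+\varphi$ and $F=n\omega+\vartheta$. The equation for the front becomes

$$(3.2)\qquad \partial_t\varphi=\varphi''+\vartheta+g(\omega t,\varphi),\qquad g(\tau,\varphi)=-\sum_kb_k\sin(\varphi+k\tau).$$

Shifting $\varphi$ by $\pi$ changes the signs of all $b_k$. We may therefore assume that $b_0=\beta^2$ with $\beta>0$. The averaged equation $\varphi''=b_0\sin\varphi$ has the kink $U_0(s)=4\arctan e^{\beta s}$.

LEMMA 3.2. *For large $\omega$ there is $\vartheta=o(1)$ for which Assumption 2.1 holds. In the variable $\varphi$, the front $U$ converges to $U_0$ uniformly, with all its $s$-derivatives. Moreover $U'\le Ce^{-\beta|s|/2}$, with $C$ independent of $\omega$.*

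PROOF. On $C(\mathbb R/2\pi\mathbb Z;E)$ define

$$G_\omega v(\tau)=\int_0^\infty e^{-t}e^{t\partial_s^2}v(\tau-\omega t)\,dt,\qquad G_\infty v=(1-\partial_s^2)^{-1}\langle v\rangle .$$

The kernel $e^{-t}e^{t\partial_s^2}$ is integrable and norm continuous for $t>0$. Approximating it by step functions shows that $\|G_\omega-G_\infty\|\to0$. The function $U=U_0+v$ is a periodic solution of (3.2) if

$$(3.3)\qquad v=G_\omega\big[U_0''+\vartheta+g(\tau,U_0+v)+v\big].$$

We add the condition $\langle v\rangle(0)=0$.

For $\omega=\infty$, the pair $(v,\vartheta)=(0,0)$ is a solution. Inverting the linearization there amounts to solving $-w''+b_0\cos(U_0)w-\vartheta=G$ in $E$, with $w(0)$ prescribed. The operator $-\partial_s^2+b_0\cos U_0$ has kernel spanned by $U_0'$, and its range is the annihilator of $U_0'$. Since $\int U_0'\neq0$ and $U_0'(0)\ne0$, the linearization is invertible. The implicit function theorem gives solutions $(v,\vartheta)$ tending to zero as $\omega\to\infty$.

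The $s$-derivatives of $U$ are bounded uniformly in $\omega$, so they converge by interpolation. The limits $U(t,\pm\infty)$ are periodic solutions of the scalar equation near $0$ and $2\pi$. Such solutions are locally unique, by the same argument applied to functions independent of $s$. So they differ by $2\pi$. Along them $\langle g_\varphi\rangle\to-b_0<0$.

It remains to study $U'$. Choose $L$ such that $|g_\varphi(\tau,U)-g_\varphi(\tau,0)|\le b_0/2$ for $|s|\ge L$ and all large $\omega$. On $[-L,L]$ we have $U'>0$ by convergence. Let

$$e(t)=\exp\int_0^t\big(g_\varphi(\omega t',0)+b_0\big)\,dt' .$$

This function is periodic and tends to one uniformly. For $|s|\ge L$, the function $U'/e$ solves a heat equation with zero order coefficient at most $-b_0/2$. The maximum principle gives positivity and the exponential bound. □

LEMMA 3.3. *Formula (3.1) holds, apart from the assertion that its leading term is nonzero.*

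PROOF. Put $\eta=1/\omega$ and $\Gamma=g_\varphi(\omega t,U)$.

*Step* 1: *a priori bounds.* Both $U'$ and $\psi$ are positive periodic solutions of linear heat equations with potential $\Gamma$, the second in reversed time. All $s$-derivatives of $\Gamma$ are bounded uniformly in $\omega$. By Harnack's inequality, periodicity and interior estimates, the $s$-derivatives of positive order of $\log U'$ and $\log\psi$ are uniformly bounded. By the equations, so are the $t$-derivatives of these logarithms and of their $s$-derivatives.

The argument of Lemma 3.2, applied to $e\psi$, gives $\psi\le C\psi(0,0)e^{-\beta|s|/2}$. Any limit of $\psi/\psi(0,0)$ is thus a time independent, decaying solution of $w''=b_0\cos(U_0)w$. Since $\int U_0'^2=8\beta$, we conclude that

$$(3.4)\qquad \psi\to\frac{U_0'}{8\beta},\qquad\Big\langle\int\psi\,ds\Big\rangle\to\frac\pi{4\beta}.$$

The convergence is locally uniform with all $s$-derivatives, and exponentially dominated.

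*Step* 2: *an exact identity.* Define

$$P=U'\psi,\qquad z=\Big(\log\frac{U'}\psi\Big)',\qquad m=(\log P)',\qquad\mathcal E=m'+\frac{m^2}4 .$$

Then $U''''\psi=\sqrt P\,(\partial_s+z/2)^3\sqrt P$. In this expression the terms of even degree in $z$ are total derivatives. Integrating the terms linear in $z$ by parts, we find

$$(3.5)\qquad \int U''''\psi\,ds=\int P\Big(\frac{z\mathcal E}2+\frac{z^3}8\Big)ds .$$

The equations for $U'$ and $\psi$ give

$$(3.6)\qquad \partial_tP=(Pz)',\qquad\partial_tz=\Big(\frac{U'''}{U'}+\frac{\psi''}\psi+2\Gamma\Big)' .$$

The first of these implies $\langle Pz\rangle=0$ for all $s$. It also implies

$$(3.7)\qquad \partial_t\mathcal E=(z'+mz)''+\frac m2(z'+mz)' .$$

*Step* 3: *the limit.* By Step 1, $z$ and its $s$-derivatives oscillate by $O(\eta)$ over a period. Differentiating $\langle Pz\rangle=0$ repeatedly in $s$ shows by induction that they are themselves $O(\eta)$, uniformly in $s$. By (3.7), $\mathcal E-\langle\mathcal E\rangle=O(\eta^2)$ uniformly.

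Let $P_0=U_0'^2/(8\beta)$ and $m_0=P_0'/P_0$, and let $\mathcal A$ be the operator on the right-hand side of (3.7) with $m_0$ in place of $m$. Since $U_0'''/U_0'=b_0\cos U_0$, the second equation in (3.6) gives

$$\partial_\tau(z/\eta)\to-2\sum_{k\ne0}b_k\big(\cos(U_0+k\tau)\big)' .$$

Every limit of $z/\eta$ has mean zero, because $\langle Pz\rangle=0$. Introduce

$$A=U_0'e^{iU_0},\qquad Z_j(\tau)=\sum_{k\ne0}\frac{b_k}{k^j}e^{ik\tau}.$$

Integrating in $\tau$ and using (3.7), we obtain

$$\frac z\eta\to-2\operatorname{Re}(AZ_1),\qquad\frac{\mathcal E-\langle\mathcal E\rangle}{\eta^2}\to-2\operatorname{Im}(Z_2\,\mathcal AA).$$

Since $\langle Pz\rangle=0$, we may replace $\mathcal E$ by $\mathcal E-\langle\mathcal E\rangle$ in the time average of (3.5). We have $\langle Z_1Z_2\rangle=0$, $\langle\bar Z_1Z_2\rangle=\Sigma_2$ and $\langle Z_1^2\bar Z_1\rangle=\Sigma_3$, and $\langle Z_1^3\rangle$ is real. Dominated convergence therefore yields

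$$(3.8)\qquad \begin{aligned}\eta^{-3}\Big\langle\int U''''\psi\,ds\Big\rangle\to{}&\Sigma_2\int P_0\operatorname{Im}(\bar A\,\mathcal AA)\,ds\\&-\int P_0U_0'^3\Big(\frac34\Sigma_3\cos U_0+\frac14\langle Z_1^3\rangle\cos3U_0\Big)ds .\end{aligned}$$

*Step* 4: *the integrals.* The first integral scales like $\beta^5$ and the second like $\beta^3$, so we compute them for $\beta=1$. Put $\mathsf s=\sin(U_0/2)$ and $\mathsf c=\cos(U_0/2)$. Then

$$U_0'=2\mathsf s,\qquad\mathsf s'=\mathsf{sc},\qquad\mathsf c'=-\mathsf s^2,\qquad P_0=\mathsf s^2/2,\qquad m_0=2\mathsf c .$$

We find

$$(A'+m_0A)'=e^{iU_0}\big(6\mathsf{sc}^2-14\mathsf s^3+20i\,\mathsf s^2\mathsf c\big),\qquad(\mathsf c-\partial_s)(P_0\bar A)=e^{-iU_0}\big(-2\mathsf s^3\mathsf c+2i\,\mathsf s^4\big).$$

After one integration by parts, the first integral in (3.8) is the integral of the imaginary part of the product of these two functions. That imaginary part is $-28\mathsf s^5$. Since $ds=dU_0/(2\mathsf s)$ and $\mathsf s^4=(3-4\cos U_0+\cos2U_0)/8$, we have

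$$\int\mathsf s^5ds=\frac{3\pi}8,\qquad\int4\mathsf s^5\cos U_0\,ds=-\pi,\qquad\int\mathsf s^5\cos3U_0\,ds=0 .$$

As $P_0U_0'^3=4\mathsf s^5$, the limit in (3.8) equals

$$-\frac{21\pi}2\beta^5\Sigma_2+\frac{3\pi}4\beta^3\Sigma_3=\frac{3\pi}4\beta^3\,\Theta_n(a).$$

Division by (3.4) gives $\kappa=3b_0^2\Theta_n\eta^3+o(\eta^3)$ for $b_0>0$. Since $\Theta_n$ is odd in $(b_k)$, the general formula follows. □

LEMMA 3.4. *For every $n\ge1$, the entire function $\Theta_n$ is not identically zero.*

PROOF. We compute the coefficient of $a^n$. For $i\ge0$ we have $b_{n\pm i}=(\pm a/2)^i/i!+O(a^{i+2})$. So the leading term of $b_0\Sigma_2$ is $(-a/2)^n/(n!\,n^3)$. By symmetry in $k$ and $l$,

$$\Sigma_3=2\sum\frac{b_kb_lb_{k+l}}{k(k+l)^2}.$$

The terms of lowest order are those with $k=n-i$ and $l=n-i'$, where $0\le i,i'<n$ and $j:=i+i'\le n$. They give

$$\frac2{n!}\Big(\frac a2\Big)^n\sum_{i,i'}(-1)^j\binom nj\binom ji\frac1{(n-i)(2n-j)^2}.$$

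Write $1/(n-i)=\int_0^1x^{n-i-1}dx$ and $(2n-j)^{-2}=\int_0^1y^{2n-j-1}\log(1/y)\,dy$. Apply the binomial theorem to the integrand, and remove the excluded terms $i=n$ and $i'=n$. The sum becomes $(-1)^n(Y_n-1)/n^3$, where

$$Y_n=n^3\int_0^1\!\!\int_0^1\frac{(1+x(1-y))^n-1}x\,y^{n-1}\log\frac1y\,dx\,dy=\sum_{j=1}^n\frac1j\prod_{i=1}^j\frac{n-i+1}{n+i}\ \sum_{i=0}^j\frac{n^2}{n+i}.$$

Therefore

$$\Theta_n(a)=\frac{2\,(Y_n-8)}{n!\,n^3}\Big(-\frac a2\Big)^n+O(a^{n+1}).$$

Each term in the sum for $Y_n$ increases with $n$. We have $Y_3=411/80<8$, while the first three terms of $Y_4$ already add up to more than $8.19$. Hence $Y_n\ne8$ for all $n$. □

This completes the proof of Theorem 3.1. For the first step, for instance, $\Theta_1(a)=29a/4+O(a^3)$.

3.2. *Subharmonic response.* Let $r_x(t)=r(t,X_x(t))$, where $r$ is smooth and has the same periods as $f$. Then (2.1) is a potential type Markov process with $T$-periodic drift. We identify configurations which differ by a global shift in $2\pi\mathbb Z$.

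THEOREM 3.5. *In the situation of Theorem 2.3, let $B_-\le Kr\le B_+$, with $K$ large and $\varepsilon\le\varepsilon_0(K)$. There are $q$ distinct probability laws which are permuted cyclically by the evolution over one period $T$. For every positive rational $p/q$ there are drifts $f$ to which this applies.*

PROOF. The drift is globally Lipschitz on the space with norm $(\sum_xe^{-|x|}X_x^2)^{1/2}$. So $X(iqT)-2\pi pi$, $i\ge0$, is a Feller chain on that space. Start it from $u_0(0)$. By (2.5), its coordinates have uniformly bounded second moments, and its laws are tight. A limit of their Cesàro averages is invariant.

The image of this law at time $iT$ is concentrated within $O(1/K)$ of $u_0(iT)$, in mean square. The points $u_0(iT)$, $0\le i<q$, are distinct modulo $2\pi$. Hence the $q$ images are distinct for large $K$.

For the last assertion, take $f$ from Theorem 3.1 with $n=p$. The drift $f(t,qu)/q$ satisfies Assumption 2.1 with rotation number $p/q$, solution $u_0/q$ and front $U/q$. Its anisotropy coefficient is $\kappa/q\ne0$. □

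The additional periodicity in $u$ of this example plays no protective role, since $r$ need only be $2\pi$-periodic. By Theorem 2.3, the subharmonic rhythm even survives perturbations which are neither periodic nor local nor of potential type.

3.3. *Perfect stochastic resonance.* So far the forcing has been strong enough to move the array without noise. We finally make it subthreshold, by superposing a fine corrugation on the potential. Suppose that $h$ is bounded. Take $f$, $K$ and a constant bias $r$ as in Theorem 2.3, and fix

$$M>\sup|f|+|r|+2dK\sup|h| .$$

For $m\in\mathbb N$, consider (2.1) with the additional drift $M\cos(mX_x)$ and the initial condition $X\equiv u_0(0)$.

THEOREM 3.6. *There is $\varepsilon_2>0$ such that, for every $\varepsilon_1\in(0,\varepsilon_2)$ and all large $m$:*

(a) *for $\varepsilon=0$, no unit ever moves farther than $2\pi/m$ from its starting point;*

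(b) *for every $\varepsilon\in[\varepsilon_1,\varepsilon_2]$, the array is exactly locked in the sense of (2.5).*

PROOF. The total drift of $X_x$ is positive where $\cos(mX_x)=1$ and negative where $\cos(mX_x)=-1$. This gives (a).

For (b) we apply Proposition 2.6 to

$$N_x(t)=\sqrt\varepsilon\,W_x(t)+\int_0^tM\cos(mX_x)\,dt' .$$

The function $\Psi(u)=-2M\cos(mu)/(\varepsilon m^2)$ satisfies $\varepsilon\Psi''/2=M\cos(mu)$. The total drift is bounded by $2M$. Itô's formula for $\Psi(X_x)$ therefore gives, for $t\in[t_{n-1},t_n]$,

$$N_x(t)-N_x(t_{n-1})=\sqrt\varepsilon\int_{t_{n-1}}^t\big(1-\Psi'(X_x)\big)\,dW_x+O\Big(\frac1{\varepsilon m}\Big),$$

with a deterministic bound on the error. For large $m$ and all $\varepsilon\ge\varepsilon_1$, the error is at most $\varrho/2$ and $|\Psi'|\le1$.

The stochastic integrals belonging to different pairs $(x,n)$ are orthogonal continuous martingales, each with total quadratic variation at most $4\varepsilon_2t_*$. By Knight's theorem ([13], Chapter V), they are time changes of independent Brownian motions $B_{x,n}$ on an extension of the probability space. Hence (2.10) holds with

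$$\chi_{x,n}=\Big(\max_{t\le4\varepsilon_2t_*}|B_{x,n}(t)|-\frac\varrho2\Big)^+,$$

provided that $\varepsilon_2$ is small enough. □

For $p\ne0$, the sustained motion in Theorem 3.6 exists only because of the noise. Nevertheless its frequency equals the prescribed multiple of the driving frequency exactly, and its phase does not diffuse. Optimal tuning is thus attained without error, on a whole interval of noise intensities.
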